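\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\lam}{\lambda}

\begin{document}

\title{Symplectic link homology for all minuscule weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kamnitzer attached a fibration of affine varieties to any complex reductive group and any sequence of minuscule weights, and proposed using it to build link homology theories like those of Seidel--Smith and Manolescu. We carry out this proposal for every group and every minuscule colouring. The resulting Floer cohomology groups are link invariants, defined and graded over the integers. For $SL_2$ they are symplectic Khovanov homology, and for every non-central minuscule weight they detect the unknot. The proofs rest on a description of the fibres as complements of explicit divisors in a fixed product of flag varieties.
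\end{abstract}
\maketitle

\section{Introduction}

Throughout, $G$ denotes a complex reductive group. An oriented link whose components are coloured by dominant weights of $G$ has a quantum polynomial invariant. Such polynomials have been lifted to homology theories by algebraic geometry in type $A$ \cite{CK}, and by diagrammatic algebra in general \cite{W}. Link homology theories defined by Lagrangian Floer cohomology are much scarcer.

Seidel--Smith \cite{SS} found one for $SL_2$, and Abouzaid--Smith \cite{AS} proved that it is Khovanov homology in characteristic zero. Manolescu \cite{M} treated the standard representation of $SL_m$. He asked about other groups and representations, and singled out the second Markov move as the likely difficulty \cite[Section 10]{M}. Kamnitzer \cite{K} then found the right spaces. For a configuration $x$ of points labelled by minuscule weights $\lam_1,\dots,\lam_n$, he considered the variety $Y_x$ of those Hecke modifications of the trivial $G^\vee$ bundle on $\mathbb P^1$, of type $\lam_i$ at $x_i$, which are again trivial. He identified its middle cohomology with $(V_{\lam_1}\otimes\dots\otimes V_{\lam_n})^G$, compatibly with monodromy. He left open the construction of a braid group action on the Fukaya category, and of link invariants.

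As far as we know, the invariants have remained available only in the cases of \cite{SS} and \cite{M}, whose symmetries were recently studied by Alishahi--Hendricks--Mak \cite{AHM}. Aganagic \cite{A} has proposed a different Floer-theoretic construction for general Lie algebras, using Coulomb branches with a potential. LePage--Shende \cite{LS} proved that for $\mathfrak{sl}_2$ it gives Khovanov homology.

In this paper we solve Kamnitzer's problem in the generality in which he posed it. We prove the following statements, for every $G$.
\begin{enumerate}
\item The variety $Y_x$ is the complement of an explicit divisor in $\prod_i\Gr^{\lam_i}$. The coloured braid group acts on its Fukaya category by symplectic monodromy (Proposition \ref{th:det} and Corollary \ref{th:monod}).
\item Floer cohomology in $Y_x$ defines a graded abelian group $\HH^*_G(\kappa)$, which is an invariant of the oriented link $\kappa$ coloured by arbitrary minuscule weights. For the unknot coloured by $\lam$, it is $H^*(\Gr^\lam;\Z)$ centred in degree zero (Theorem \ref{th:main}).
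\item For $G=SL_2$, this is the group of Seidel--Smith (Proposition \ref{th:SS}).
\item If $\kappa$ is a knot coloured by a non-central minuscule weight $\lam$, then
\[
\dim\HH_G(\kappa;\F_2)\ \ge\ \dim V_\lam+\dim\Kh(\kappa;\Q)-2 .
\]
In particular $\HH_G$ detects the unknot (Theorem \ref{th:detect}).
\end{enumerate}
Statement (2) covers all exterior powers for $SL_m$, the vector representations of $Sp_{2m}$ and $SO_{2m}$, the spin representations, and the representations of $E_6$ and $E_7$ of dimensions $27$ and $56$. Different components may have different colours.

We prove (1) in section 2. Neither the compactification nor its K\"ahler form depends on $x$; only the divisor moves. This allows us to dispense with vanishing cycles, since the basic Lagrangian is simply an antidiagonal. Section 3 sets up Floer cohomology. Section 4 contains the main step, the analysis of three colliding points. We deduce (2) in section 5, and (3) and (4) in section 6.

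Several ideas are borrowed. The reduction of the Markov moves to collisions of two and three points follows \cite{SS,M}. Our divisor is the theta divisor, written in terms of the classical rational $r$-matrix. That the antidiagonal avoids it is a finite-dimensional form of the identification of the affine Grassmannian with a group of unitary loops \cite{PS}. Controlling strips by a holomorphic function to $\C$ is a familiar device, used for example in \cite{AS}. For (4) we use the localization theorem of \cite{AHM}, which extends \cite{SS2,L}. We also follow the way that \cite{AHM} applies it to reduce the rank in Manolescu's theory. Nothing else depends on \cite{AHM}.

We do not treat non-minuscule weights, for which $\overline{\Gr^\lam}$ is singular, so we obtain nothing for $G_2$, $F_4$ and $E_8$. Like those of \cite{SS,M}, our groups have only one grading, and we identify them with an algebraic theory only for $SL_2$. For the standard representation of $SL_m$ with $m\ge3$ our varieties are Manolescu's. We expect the groups to agree, but we have not compared the Lagrangians.

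\section{The fibration}
We first rewrite Kamnitzer's varieties in terms of linear algebra, and then study how they change when the points move.

\subsection{Flag varieties}
Let $H$ be the adjoint group of $G^\vee$, with Lie algebra $\h$ and Killing form $\langle\,,\rangle$. Fix a maximal compact subgroup $K\subset H$, and let $\xi\mapsto\xi^*$ be the antilinear involution of $\h$ which is $-1$ on its Lie algebra. We call $\xi$ Hermitian if $\xi^*=\xi$, and we put $\|\xi\|^2=\langle\xi,\xi^*\rangle$.

A dominant weight $\lam$ of $G$ gives a Hermitian element of $\h$. It is minuscule if the eigenvalues of $\ad\lam$ lie in $\{-1,0,1\}$, and central if this element is zero. All our weights are minuscule, and $\lam^\vee=-w_0\lam$ is the dual weight.

Let $O_\lam$ be the adjoint orbit of $-\lam$. Each $h\in O_\lam$ gives an eigenspace decomposition $\h=\h_{-1}\oplus\h_0\oplus\h_1$. For $c\in\C^\times$, the element $c^h\in H$ acts on $\h_k$ by $c^k$. The subspaces $p=\h_1$ which arise in this way form a flag variety $X_\lam$, whose dimension we call $d_\lam$. Each $p$ is abelian and isotropic, $p^\perp=\h_0\oplus\h_1$, and $T_p^*X_\lam=p$. The map $O_\lam\to X_\lam$ is an affine bundle with fibres $h+p$.

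We call $p\in X_\lam$ and $q\in X_{\lam^\vee}$ opposite if the Killing form pairs them perfectly. In that case there is a unique $h=h(p,q)\in O_\lam$ with $\h_1=p$ and $\h_{-1}=q$. This identifies $O_\lam$ with the variety of opposite pairs. The Hermitian elements of $O_\lam$ form a single $K$ orbit, namely
\[
\Delta_\lam=\{(p,p^*)\}\subset X_\lam\times X_{\lam^\vee}.
\]

\subsection{The determinant}
A \emph{configuration} $x$ consists of distinct points $x_1,\dots,x_n\in\C$ with labels $\lam_1,\dots,\lam_n$ whose sum lies in the root lattice of $G$. Put $\oY=\prod X_{\lam_i}$, and let $\K$ be its canonical bundle. On $T_p^*\oY=\bigoplus p_i$ we define a skew form
\[
\pi_x(\zeta,\xi)=\sum_{i\ne j}\frac{\langle\zeta_i,\xi_j\rangle}{x_i-x_j},
\qquad\text{and we put}\qquad \theta_x=\det\pi_x\in H^0(\oY,\K^{-2}).
\]
Write $S_\xi(z)=\sum\xi_i/(z-x_i)$, and let $c_i(\xi)$ be the constant term of the Laurent series of $S_\xi$ at $x_i$. Then $\pi_x(\zeta,\xi)=\sum\langle\zeta_i,c_i(\xi)\rangle$.

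\begin{Proposition}\label{th:det}
We have $\oY=\prod\Gr^{\lam_i}$ and $Y_x=\{\theta_x\ne0\}$.
\end{Proposition}
\begin{proof}
A Hecke modification $P$ of type $\lam_i$ at $x_i$ is determined by a point $p_i\in X_{\lam_i}$. Near $x_i$, the sections of the associated bundle $\h_P$ are the $\h$-valued functions with at most a simple pole, with residue in $p_i$ and constant term in $p_i^\perp$. Hence $\xi\mapsto S_\xi$ identifies $\ker\pi_x$ with $H^0(\h_P(-\infty))$.

By Grothendieck's theorem, $P$ is induced from $\mathcal O(1)$ by a cocharacter of $G^\vee$. This cocharacter lies in the root lattice of $G$, by our assumption on the labels. The group $H^0(\h_P(-\infty))$ vanishes exactly when the cocharacter is central, and so exactly when it is zero.
\end{proof}

The next formula removes two points with dual labels. Suppose $\lam_1=\mu$ and $\lam_2=\mu^\vee$, and put $d=d_\mu$. Let $x'=(x_3,\dots,x_n)$, with corresponding product $\oY'$. Let $\delta$ be the determinant for the two-point configuration $(1,0)$ labelled $(\mu,\mu^\vee)$. It is $H$-invariant, and it is non-zero exactly on $O_\mu$. On the open set $U\subset\oY$ where $p_1,p_2$ are opposite, put
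\[
h=h(p_1,p_2),\qquad g(z)=\Big(\frac{z-x_1}{z-x_2}\Big)^h,\qquad
R(p)=\big(h,(g(x_j)p_j)_{j\ge3}\big).
\]
Then $R:U\to O_\mu\times\oY'$ is an isomorphism.

\begin{Lemma}\label{th:reduce}
On $U$ we have $\theta_x=(x_1-x_2)^{-2d}\,R^*(\delta\,\theta_{x'})$.
\end{Lemma}
\begin{proof}
The block of $\pi_x$ on $p_1\oplus p_2$ has determinant $(x_1-x_2)^{-2d}\delta$. We compute its Schur complement. Extend $\xi'\in\bigoplus_{j\ge3}p_j$ to the unique vector $\xi$ which is $\pi_x$-orthogonal to $p_1\oplus p_2$. Then $c_1(\xi)\in p_1^\perp$ and $c_2(\xi)\in p_2^\perp$. So $gS_\xi$ is regular at $x_1$ and $x_2$, and it vanishes at infinity. Therefore $gS_\xi=S_{g\xi'}$, where $g\xi'=(g(x_j)\xi_j)_{j\ge3}$.

Comparing constant terms at $x_j$, we find that $g(x_j)^{-1}c_j(g\xi')-c_j(\xi)$ is a multiple of $[h,\xi_j]$. For $\zeta_j\in p_j$ we have $\langle\zeta_j,[h,\xi_j]\rangle=\langle h,[\xi_j,\zeta_j]\rangle=0$, since $p_j$ is abelian. Hence the Schur complement is $\pi_{x'}(g\zeta',g\xi')$. The lemma follows because $dR$ is block triangular.
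\end{proof}

A section of $\K^{-2}$ is determined linearly by its values at finitely many points of $U$. So whenever the restrictions to $U$ of a family of sections extend holomorphically to further parameter values, the family itself extends. In particular,
\begin{equation}\label{eq:limit}
(x_1-x_2)^{2d}\,\theta_x\longrightarrow\delta\,\theta_{x'}\qquad\text{as }x_1\to x_2 .
\end{equation}

\subsection{Monodromy}
The norm on $\h$ gives a metric on the ample bundle $\K^{-2}$. Put
\[
\phi_x=-\log\|\theta_x\|^2,\qquad\omega=dd^c\phi_x .
\]
The form $\omega$ does not depend on $x$. It extends to $\oY$ as a sum of $K$-invariant K\"ahler forms on the factors. Since $p\mapsto p^*$ is an antiholomorphic isometry, $\Delta_\lam$ is Lagrangian. The gradient $\nabla\phi_x$ is a Liouville vector field for $\omega$ on $Y_x$.

\begin{Lemma}\label{th:estimate}
Locally uniformly in $x$, we have $|\partial\phi_x/\partial x_i|\le C(1+|\nabla\phi_x|)$ on $Y_x$, and $|\nabla\phi_x|\to\infty$ as $\phi_x\to\infty$.
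\end{Lemma}
\begin{proof}
Let $y$ be obtained from $x$ by moving $x_1$ to a nearby point $y_1$. Define a diffeomorphism $F$ of $\oY$ by fixing $p_1$ and acting on $p_j$, for $j\ge2$, by
\[
\Big(\frac{x_j-x_1}{x_j-y_1}\Big)^{h(p_1,p_1^*)} .
\]
The same group elements give isomorphisms $\tilde F:\bigoplus p_j\to\bigoplus F(p)_j$, equal to the identity on $p_1$. We claim that
\begin{equation}\label{eq:move}
\det\pi_x=\det\pi_y(\tilde F\,\cdot,\tilde F\,\cdot).
\end{equation}
To see this, choose an auxiliary point $a$ with label $\lam_1^\vee$. Consider the configuration $(x_1,a,y_1,x_2,\dots,x_n)$ at points of the form $(p_1,p_1^*,p_1,\dots)$. Apply Lemma \ref{th:reduce} once to the pair $(x_1,a)$ and once to the pair $(y_1,a)$. In each case $g$ acts on the remaining copy of $p_1$ by a scalar, and in each case the total scalar factor is
\[
(x_1-y_1)^{2d}(x_1-a)^{-2d}(y_1-a)^{-2d}\,\delta(p_1,p_1^*).
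\]
Cancelling it gives \eqref{eq:move}, which also holds trivially for $y=x$.

Thus $\phi_y\circ F-\phi_x$ extends to a smooth function on $\oY$, depending smoothly on $x$ and $y$. Differentiating at $y=x$ gives the first estimate. For fixed $x$, the second follows from the \L ojasiewicz inequality $|\nabla f|\ge cf^\alpha$, with $\alpha<1$, which holds near the zeros of the real analytic function $f=\|\theta_x\|^2$. Composing the maps $F$ for the different points makes it locally uniform.
\end{proof}

\begin{Corollary}\label{th:monod}
Over any compact set of configurations, the sets $\{\phi_x\le c\}$ form a bundle of Liouville domains for all large $c$. Hence the coloured braid group acts on the completion of $Y_x$ by exact symplectomorphisms, up to isotopy, and so on its derived Fukaya category, up to isomorphism of functors.
\end{Corollary}
\begin{proof}
Large values of $\phi_x$ are regular, uniformly in $x$, by Lemma \ref{th:estimate}. A deformation of Liouville domains is trivialized on the completions by Moser's argument \cite[Section 11.2]{CE}.
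\end{proof}

On middle cohomology this is the action computed in \cite[Proposition 2.8]{K}.

\section{Floer cohomology in the fibres}
We will need degenerate fibres too, so let $\vartheta$ be any non-zero section of $\K^{-2}$. The variety $Y_\vartheta=\{\vartheta\ne0\}$ is affine, and $\phi=-\log\|\vartheta\|^2$ is an exhausting potential for $\omega$ on it.

\subsection{Branes}
From now on each marked point also carries a sign. Let $\V$ be the sum of the bundles $TX_{\lam_i}$ over the positive points. A \emph{brane} in $Y_\vartheta$ is a closed, simply connected Lagrangian $L$ such that $TL\oplus\V$ is spin, together with a grading. The grading is a function $a_L:L\to\mathbb R$ such that $e^{2\pi ia_L}$ is the phase of the quadratic volume form $\vartheta^{-1}$ on $TL$. Gradings are always carried along deformations by continuity.

Branes are exact, their isotopies are Hamiltonian, and their spin structures are unique up to isomorphism. So two branes have Floer cohomology groups $HF^*(L,L')$, defined and graded over $\Z$ and invariant under isotopy (see \cite{S}, and \cite{M} for relative spin structures in this context). The degree of an intersection point is $a_{L'}-a_L$ plus a term which depends only on the tangent spaces. We have $HF^*(L,L)=H^*(L)$. Over a field, $HF^k(L,L')$ is dual to $HF^{\dim L-k}(L',L)$.

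We use tame almost complex structures $J$, depending on the $[0,1]$ coordinate of the strip, which equal the complex structure $I$ outside a compact set $Z\supset L\cup L'$. Regular such $J$ exist arbitrarily close to $I$. By the maximum principle, all strips lie in $\{\phi\le\max_Z\phi\}$.

\begin{Lemma}\label{th:open}
If $L,L'$ are branes in $Y_\vartheta$, then they are branes in $Y_{\vartheta'}$ for all $\vartheta'$ near $\vartheta$, with the same Floer cohomology.
\end{Lemma}
\begin{proof}
Make them transverse and fix $J$ and $Z$. For $\vartheta'$ near $\vartheta$, the sublevel set which confines the strips in either variety is contained in the other variety. So the two complexes are identical.
\end{proof}

\subsection{Changing the potential}
\begin{Lemma}\label{th:potential}
Let $S\subset\{\phi<c-1\}$ be compact. Let $\psi$ be a smooth function which is plurisubharmonic near $\{\phi\le c+1\}$, and strictly so near $S$. Then there is a compactly supported function $\rho$ on $Y_\vartheta$ such that $\omega+dd^c\rho$ is K\"ahler, and is a positive constant multiple of $dd^c\psi$ near $S$. The same holds in compact smooth families of $(\vartheta,S,\psi)$.
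\end{Lemma}
\begin{proof}
Let $\chi\ge0$ vanish near $S$ and equal $1$ outside a small neighbourhood of $S$. For small $\varepsilon>0$, the function $\psi+\varepsilon\chi\phi$ is strictly plurisubharmonic on $\{\phi\le c+1\}$. Rescale it to have absolute value less than $1/2$ there, and take its regularized maximum with $\phi-c$. The result equals $\phi-c$ near $\{\phi=c+1\}$, so we can write it as $\phi-c+\rho$ and extend $\rho$ by zero. The constants can be chosen uniformly in a compact family.
\end{proof}

Suppose now that $L\subset S$ satisfies the definition of a brane with $dd^c\psi$ in place of $\omega$. Moser's argument for the path $\omega+\tau\,dd^c\rho$ gives a compactly supported diffeomorphism, depending smoothly on $\rho$, which takes $L$ to a brane for $\omega$. The admissible $\rho$ for which $L$ is Lagrangian form a convex set. So the isotopy class of this brane depends only on $L$, and we say that $L$ \emph{represents} it. Smooth families of such $L$ give smooth families of branes.

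If $L$ and $L'$ are Lagrangian for the same $\psi$, then the Floer cohomology of the branes they represent is computed from $L$ and $L'$ themselves, using $\omega+dd^c\rho$. If $\psi$ is a global exhausting K\"ahler potential, this is also their Floer cohomology for $dd^c\psi$, since both forms tame any $J$ close to $I$.

\subsection{Parallel transport}
\begin{Proposition}\label{th:transport}
Let $x_t$, $t\in[0,1]$, be a path of configurations. Every brane $L_0$ in $Y_{x_0}$ extends to a smooth family of branes $L_t\subset Y_{x_t}$. The isotopy class $TL_0$ of $L_1$ depends only on that of $L_0$ and on the homotopy class of the path. The operation $T$ is compatible with composition of paths and preserves Floer cohomology.
\end{Proposition}
\begin{proof}
Along a trajectory of the time-dependent vector field $-\nabla\phi_{x_t}$, Lemma \ref{th:estimate} gives
\[
\tfrac{d}{dt}\phi_{x_t}\le C(1+|\nabla\phi_{x_t}|)-|\nabla\phi_{x_t}|^2\le C+C^2/4 .
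\]
So the forward flow exists and stays in $Y_{x_t}$. It rescales $\omega$, and hence takes branes to branes. If $L_t$ is any family of branes, then flowing $L_\tau$ from time $\tau$ to time $1$ gives an isotopy from the image of $L_0$ to $L_1$. The flow depends smoothly on the path, which gives homotopy invariance. Finally, for two families of branes, Floer cohomology is locally constant in $t$ by Lemma \ref{th:open} and isotopy invariance.
\end{proof}

\section{Semilocal geometry}
In this section we study collisions of two and of three points. We write $d=d_\mu$.

\subsection{Two points}
Fix a grading of $\Delta_\mu$ with respect to $\delta$. Let $\gamma$ be an embedded arc from a negative point $x_b$ labelled $\mu^\vee$ to a positive point $x_a$ labelled $\mu$, avoiding the other points. A \emph{grading} of $\gamma$ is a real lift $\alpha$ of the argument of its tangent vector at $x_b$. Let $x'$ be the configuration with $x_a$ and $x_b$ removed, and let $A$ be a brane in $Y_{x'}$.

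Slide $x_a$ along $\gamma$ towards $x_b$. By \eqref{eq:limit}, once the two points are close enough, $\Delta_\mu\times A$ is a brane in the corresponding fibre. We give it the grading which in the limit is
\begin{equation}\label{eq:grading}
a_{\Delta_\mu}+a_A+d\alpha/\pi .
\end{equation}
Transporting back along $\gamma$, we obtain an isotopy class of branes $\cup_\gamma A$ in $Y_x$.

Suppose that $(x_t,\gamma_t)$ is a family of configurations with graded arcs. Let $T$ and $T'$ be transport along $x_t$ and $x'_t$. Then
\begin{equation}\label{eq:natural}
T(\cup_{\gamma_0}A)=\cup_{\gamma_1}(T'A).
\end{equation}
Indeed, extend $A$ to a family $A_t$. By compactness we can shorten all the arcs at once, until every $\Delta_\mu\times A_t$ lies in the corresponding fibre. Then \eqref{eq:natural} follows from Proposition \ref{th:transport}.

\subsection{Three points}
Let $x_1,x_2,x_3$ have labels $\mu,\mu^\vee,\mu$ and signs $+,-,+$. Let $\gamma$ and $\gamma'$ be arcs from $x_2$ to $x_1$ and to $x_3$, with gradings $\alpha$ and $\alpha'$, whose union is a smooth embedded arc. Let $x'$ be obtained by replacing the three points with a single positive point on this arc, labelled $\mu$. We use transport along the arc to identify the branes for its different positions.

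\begin{Theorem}\label{th:zigzag}
There is a constant $c_\mu$, depending only on $\mu$, such that for all branes $A,A'$ in $Y_{x'}$,
\[
HF^{k+c_\mu+d(\alpha'-\alpha)/\pi}(\cup_\gamma A,\cup_{\gamma'}A')\cong HF^k(A,A').
\]
\end{Theorem}

The plan is to pass to a limiting variety which maps to $Y_{x'}$. There we represent the two branes by bundles over $A$ and $A'$, and show that all strips lie in a section.

\begin{proof}
By \eqref{eq:natural} and \eqref{eq:grading}, we may assume that the arc is a short horizontal segment with midpoint $x_2$, and that $\alpha=\pi$ and $\alpha'=0$. Place the new point of $x'$ at $x_2$. Write $Y'=Y_{x'}$, with section $\theta'$, potential $\phi'$ and background bundle $\V'$. For $y\in Y'$, let $p_0(y)\in X_\mu$ be the coordinate at the new point. We may assume that $A$ and $A'$ are transverse.

\smallskip\noindent\emph{Step 1: the limiting varieties.}
Consider the configurations
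\[
x_1=x_2-\epsilon t,\qquad x_3=x_2+\epsilon s,\qquad s+t=1,\qquad s\in[\tfrac12,1).
\]
Let $U$ be the set where $p_1$ is opposite to $p_2$, and $U'$ the set where $p_3$ is opposite to $p_2$. On these sets put $h=h(p_1,p_2)$ and $h'=h(p_3,p_2)$ respectively.

By Lemma \ref{th:reduce}, the sections $\vartheta_{\epsilon,s}=(\epsilon t)^{2d}\theta_x$ extend holomorphically to $\epsilon=0$ and to $s=1$. On $U$, the section $\vartheta_{0,s}$ is the pull-back of $\delta\theta'$ under $(h,y)$, where
\[
y=(s^{-h}p_3,\,p_4,\dots,p_n).
\]
Let $E_s=\{\vartheta_{0,s}\ne0\}$. Then $(h,y):E_s\cap U\to O_\mu\times Y'$ is an isomorphism. For $s=1$ we have $\vartheta_{0,1}=\delta\theta'$, so that $E_1=O_\mu\times Y'$.

For $s\ne1$, the same lemma gives an isomorphism $(h',y'):E_s\cap U'\to O_\mu\times Y'$, where $y'=(t^{-h'}p_1,p_4,\dots,p_n)$. On $U\cap U'$ we have $h'-h\in p_2=\h_{-1}(h)$. Hence $s^{-h}h'=h+s(h'-h)$, and symmetrically $t^{-h'}h=h'+t(h-h')$. These are equal, so $y=y'$ and
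\begin{equation}\label{eq:mid}
h(p_0(y),p_2)=th+sh'.
\end{equation}
The complement of $U\cup U'$ has codimension at least two, and $Y'$ is affine. By Hartogs' theorem, $y$ extends to a map $E_s\to Y'$. Applying the theorem on the total space of the family shows that it is holomorphic in $s$, including at $s=1$.

\smallskip\noindent\emph{Step 2: functions on the fibres.}
An affine bundle over an affine variety has a section. So there is a morphism $\eta:Y'\to O_\mu$ lifting $p_0$. Using the grading of $\h$ defined by $\eta=\eta(y)$, write
\[
h-\eta=a_1+a_0+a_{-1},\qquad h'-\eta=b_1+b_0+b_{-1}.
\]
On $U\cap U'$ we have $h(p_0,p_2)=\eta+v=e^{-\ad v}\eta$ for some $v\in\h_1$. Put $r=t/s$. Then \eqref{eq:mid} gives $b_0=-ra_0$ and $b_{-1}=-ra_{-1}$.

We have $p_2=e^{-\ad v}\h_{-1}$ and $h\in h(p_0,p_2)+p_2$. Hence $h=e^{-\ad v}(\eta+a_{-1})$. Expanding, we get $a_0=-[v,a_{-1}]$ and $a_1=(1+\frac12\ad a_0)v$. Likewise $b_1=(1+\frac12\ad b_0)v$. Since $a_0$ and $b_0$ commute, it follows that
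\begin{equation}\label{eq:f}
\big(1-\tfrac r2\ad a_0\big)a_1+a_0+a_{-1}
=\big(1-\tfrac1{2r}\ad b_0\big)b_1-\tfrac1r(b_0+b_{-1}).
\end{equation}
The left side is regular on $E_s\cap U$. For $s\neq1$, the right side is regular on $E_s\cap U'$. By Hartogs' theorem again, they define a map $f=f_1+f_0+f_{-1}:E_s\to\h$, holomorphic in $s$.

\smallskip\noindent\emph{Step 3: fibred Lagrangians.}
Write $\eta=e^{-\ad u}h(p_0,p_0^*)$ with $u=u(y)\in p_0$. Conjugating $*$ by $e^{-\ad u}$ gives an involution of $\h$ depending smoothly on $y$, for which $\eta(y)$ is Hermitian. For the rest of the proof, $*$ and ``Hermitian'' refer to this involution, and $\|\cdot\|_y$ is the associated norm.

The section $\eta$ reduces the holomorphic structure group of $Y'\times\h$ to the centralizer of $\mu$, and $*$ reduces it smoothly to a maximal compact subgroup of that centralizer. The Chern connection $\nabla$ therefore preserves $\eta$, $*$, the bracket and the Killing form.

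For a Hermitian $k\in O_\mu$, write $k-\eta=k_1+k_0+k_1^*$, and let $B$ be the operator $1-\frac r2\ad k_0$ on $\h_1$. The operator $1+\ad k_0$ on $\h_1$ is a compression of $\ad k$, so its eigenvalues are at most $1$. Hence $B\ge1$, and we may put
\[
\hat k=\eta+B^{-1/2}k_1+k_0+(B^{1/2}k_1)^* .
\]
We claim that $\hat k\in O_\mu$. We use Harish-Chandra's strongly orthogonal roots \cite[Chapter VIII, \S7]{H}. They give commuting $\mathfrak{sl}_2$ triples $(e_i,\ell_i,e_i^*)$ with $e_i\in\h_1$, such that every Hermitian element of $O_\mu$ is conjugate, under the compact stabilizer of $\eta$, to one of the form
\[
k=\eta+\sum(z_ie_i+m_i\ell_i+\bar z_ie_i^*).
\]
For such $k$ we have $Be_i=(1-rm_i)e_i$. So $\hat k$ is the image of $k$ under an element of the torus generated by the $\ell_i$, which proves the claim.

The map $k\mapsto\hat k$ is an embedding, and it is tangent to the identity at $\eta$. Define
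\[
\Lambda_s=\{(\hat k,y): y\in A,\ k\in O_\mu\text{ Hermitian}\}\subset E_s\cap U .
\]
On $\Lambda_s$ we have $f=B^{1/2}k_1+k_0+(B^{1/2}k_1)^*$, which is Hermitian. Also $(y,f)$ is an immersion near $\Lambda_s$, since $B$ is invertible. Put
\[
\psi=C\phi'(y)+\|f\|_y^2 .
\]
On any compact subset of $Y'\times\h$ this expression is strictly plurisubharmonic for large $C$. So Lemma \ref{th:potential} applies with $S=\Lambda_s$. The form $d^c\|f\|_y^2$ is a multiple of $\operatorname{Im}\langle\nabla f,f^*\rangle$. It vanishes on $\Lambda_s$, because both $f$ and its covariant derivative along $\Lambda_s$ are Hermitian. Thus $\Lambda_s$ is Lagrangian for $dd^c\psi$.

For $s=1$ we have $B=1$, so $\Lambda_1$ consists of the pairs $(h,y)$ with $y\in A$ and $h$ Hermitian. Replace $u$ by $\tau u$, for $\tau\in[0,1]$, in the definition of $*$. The resulting submanifolds of $E_1$ are Lagrangian for the potentials $C\phi'+\|h\|_y^2$, by the same argument. For $\tau=0$ we get $\Delta_\mu\times A$.

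So we have a compact family of branes in the varieties $E_s$, which starts with $\Delta_\mu\times A$ in $E_1$ and ends with the brane represented by $\Lambda=\Lambda_{1/2}$ in $E=E_{1/2}$. By compactness the whole family avoids the zeros of $\vartheta_{\epsilon,s}$ for small $\epsilon>0$, and its part in $E_1$ also does so for $s$ near $1$. By Proposition \ref{th:transport}, its last member is $\cup_\gamma A$ for the configuration $(\epsilon,\frac12)$.

Now exchange the roles of the first and third points. We obtain $\Lambda'\subset E$, fibred over $A'$, which represents $\cup_{\gamma'}A'$. By \eqref{eq:f} with $r=1$, the exchange replaces $f$ by $f_1-f_0-f_{-1}$. This does not change $\psi$, so we can apply Lemma \ref{th:potential} with $S=\Lambda\cup\Lambda'$. By Lemma \ref{th:open}, it remains to compute $HF(\Lambda,\Lambda')$ in $E$.

\smallskip\noindent\emph{Step 4: strips.}
Let $\Sigma\subset E$ be the section $\{h=\eta(y)\}$. On it $p_1=p_3=p_0$, so it is also the section $\{h'=\eta(y)\}$. Consider the holomorphic function $w=\langle f,\eta\rangle$ on $E$. On $\Lambda$ we have
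\[
w=\langle k-\eta,\eta\rangle=-\tfrac12\|k-\eta\|_y^2 ,
\]
and on $\Lambda'$ the same formula holds with the opposite sign. So $w$ is real on both Lagrangians, and it vanishes on them only along $\Sigma$. In particular $\Lambda\cap\Lambda'$ is the copy of $A\cap A'$ in $\Sigma$.

The functions $(y,f_1,f_{-1})$ identify a neighbourhood of $\Sigma$ with a neighbourhood of the zero section in the holomorphic bundle $N=\h_1\oplus\h_{-1}$ over $Y'$. There $\Lambda$ and $\Lambda'$ are the restrictions to $A$ and $A'$ of the real subbundles
\[
N_+=\{f_{-1}=f_1^*\},\qquad N_-=\{f_{-1}=-f_1^*\}.
\]
So they are transverse. The function $w$ is induced from a function on the model fibre which is invariant under the structure group. Hence $dw$ vanishes on the horizontal spaces of $\nabla$.

Choose $J'$ on $Y'$, close to $I$ and regular for $(A,A')$. Near $\Sigma$, let $J$ be $I$ on the vertical spaces and the lift of $J'$ on the horizontal spaces. Further out in the neighbourhood, deform the horizontal part back to $I$ with a cut-off function, and put $J=I$ elsewhere. If $J'$ is close enough to $I$ then $J$ is tame. By construction $w$ is $J$-holomorphic.

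Let $\mathbf u$ be a finite energy $J$-holomorphic strip. Then $w\circ\mathbf u$ is holomorphic, is real on the boundary, and tends to zero at both ends. So it vanishes identically, and the boundary of $\mathbf u$ lies in $\Sigma$. Wherever $\mathbf u$ is close to $\Sigma$, the pair $(f_1,f_{-1})\circ\mathbf u$ is a holomorphic section of the pull-back of $N$. It vanishes along the boundary. By unique continuation, $\mathbf u$ lies entirely in $\Sigma$. Thus the strips for $(\Lambda,\Lambda')$ are exactly the strips for $(A,A')$.

The linearized operator at such a strip is the direct sum of the one in $Y'$ and a normal operator. The normal operator is $\bar\partial_\nabla$ on the pull-back of $N$, with boundary conditions $N_\pm$. Since $N_\pm$ are defined over all of $Y'$, we can deform it to the operator of a constant strip, so its index is zero. If $(\xi_1,\xi_{-1})$ lies in its kernel, then $\langle\xi_1,\xi_{-1}\rangle$ is holomorphic, real on the boundary and decaying. It is therefore zero. On the boundary it equals $\pm\|\xi_1\|^2$, so the section vanishes on the boundary, and hence everywhere. Thus the normal operator is invertible, and $J$ is regular.

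\smallskip\noindent\emph{Step 5: signs and degrees.}
As a smooth bundle with compact structure group, $(N,N_\pm)$ is pulled back from $X_\mu$ by $p_0$, and each of $N_\pm$ is the pull-back of $T^*X_\mu$. Along $\Sigma$, the bundle $\V$ is the sum of $\V'$ and the pull-back of $TX_\mu$. Since $A$ and $A'$ are simply connected, our spin structures restrict along $\Sigma$ to the products of those in $Y'$ with the spin structure on $T^*X_\mu\oplus TX_\mu$.

It follows that the orientation line of a generator is its orientation line in $Y'$, tensored with the fibre of a rank one local system on $X_\mu$. This local system is trivial, as $X_\mu$ is simply connected. The sign of a strip is then its sign in $Y'$, multiplied by the sign attached to the invertible normal operator. That last sign is defined for any smooth strip in $X_\mu$, with no boundary conditions, and for any connection with the given structure group, because the proof of invertibility used nothing more. These data form a connected space, and the sign is $+1$ for a constant strip with the trivial connection. So the two complexes are isomorphic over $\Z$.

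Finally, $\vartheta_{0,s}$ is the product $\delta\theta'$ on $E_s\cap U$, and $\delta$ is $H$-invariant. At the point $(\eta(y),y)$, the tangent space of $\Lambda_s$ is an extension of $T_yA$ by an $H$-translate of a tangent space of $\Delta_\mu$. The same holds at the corresponding points during the deformation in $\tau$. So along $\Sigma$, the grading of $\Lambda$ differs from that of $A$ by a constant depending only on $\mu$, and similarly for $\Lambda'$. The contribution of $N_\pm$ to the degree of a generator is also such a constant. This gives $c_\mu$.
\end{proof}

\section{The link invariant}
Call a configuration \emph{symmetric} if it consists of positive points $x_1,\dots,x_n$ in the upper half plane, with labels $\lam_j$, and negative points $\bar x_1,\dots,\bar x_n$, with labels $\lam_j^\vee$. Put $\Delta=\prod_j\Delta_{\lam_j}\subset\oY$.

\begin{Lemma}\label{th:delta}
For every symmetric configuration, $\Delta\subset Y_x$.
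\end{Lemma}
\begin{proof}
Let $p\in\Delta$ and $\xi\in\ker\pi_x$. By symmetry, $S_\xi(\bar z)^*$ is equal to $S_\zeta(z)$ for some $\zeta\in\ker\pi_x$. At each marked point, both functions have residue in the isotropic space $p_i$ and constant term in $p_i^\perp$. So $\langle S_\xi,S_\zeta\rangle$ has no poles. It vanishes at infinity, and hence it is zero. On the real axis it equals $\|S_\xi\|^2$, so $\xi=0$.
\end{proof}

Since $T\Delta\cong\V|_\Delta$, any choice of grading makes $\Delta$ a brane.

Present a coloured oriented link $\kappa$ as the closure of a braid $\beta$, whose strands have colours $\lam_1,\dots,\lam_n$. Take $x_j=j+\sqrt{-1}$. Regard $\beta$ as a loop of configurations which moves the upper points within the upper half plane and fixes the lower points. Let $T_\beta$ be transport along this loop. Write $\beta$ as a word in half twists, and put
\[
e(\beta)=\sum_jd_{\lam_j}+\sum\pm d_\lam .
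\]
The second sum is over the half twists between two strands of the same colour $\lam$. The sign is $+$ for a clockwise twist and $-$ for a counterclockwise one. We define
\[
\HH_G^k(\kappa)=HF^{k+e(\beta)}(\Delta,T_\beta\Delta).
\]
This does not depend on the grading of $\Delta$. We write $\HH_G(\kappa;\F)$ for the cohomology of the same complex with coefficients in a field $\F$.

\begin{Theorem}\label{th:main}
Let $G$ be any complex reductive group, and let $\kappa$ be an oriented link coloured by minuscule weights.
\begin{enumerate}
\item Up to isomorphism, the finitely generated graded abelian group $\HH_G^*(\kappa)$ depends only on the coloured link $\kappa$.
\item For the unknot coloured by $\lam$, we have $\HH_G^*=H^{*+d_\lam}(\Gr^\lam;\Z)$.
\item The Euler characteristic of $\HH^*_G(\kappa)$ is $\pm\prod\dim V_\lam$, where the product is over the components of $\kappa$.
\end{enumerate}
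\end{Theorem}
\begin{proof}
For (1) we check the two Markov moves, keeping track of the colours.

Let $b$ be any braid, possibly one which changes the order of the colours. Let $\tilde b$ be the path which performs $b$ on the upper points and its reflection on the lower points. It runs through symmetric configurations, so by Lemma \ref{th:delta} it transports $\Delta$ to $\Delta$, with some grading. It also conjugates the loop $\beta$ to the loop $b\beta b^{-1}$. By Proposition \ref{th:transport} the Floer cohomology is unchanged, and clearly so is $e$.

Now add a strand of colour $\mu=\lam_n$. Let $\sigma$ be the counterclockwise half twist of $x_n$ and $x_{n+1}$, supported near the segment joining them. Write $\Delta_n$ and $\Delta_{n+1}$ for the two antidiagonals. We must compute
\[
HF(\Delta_{n+1},T_\beta T_\sigma^{\pm1}\Delta_{n+1})\cong HF(T_\beta^{-1}\Delta_{n+1},T_\sigma^{\pm1}\Delta_{n+1}).
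\]
Let $\gamma$ be the vertical segment from $\bar x_{n+1}$ to $x_{n+1}$, with grading $\alpha=\pi/2$. Shortening it through symmetric configurations shows that $\Delta_{n+1}=\cup_\gamma\Delta_n$, for a suitable grading of $\Delta_{n+1}$. By \eqref{eq:natural},
\[
T_\beta^{-1}\Delta_{n+1}=\cup_\gamma T_\beta^{-1}\Delta_n,\qquad
T_\sigma^{\pm1}\Delta_{n+1}=\cup_{\gamma'}T'\Delta_n .
\]
Here $\gamma'=\sigma^{\pm1}(\gamma)$ runs from $\bar x_{n+1}$ to $x_n$, and $T'$ moves one point from $x_n$ to $x_{n+1}$.

The arc $\gamma'$ can be pushed off $\gamma$, to the right for $\sigma$ and to the left for $\sigma^{-1}$. Rotate its initial tangent further in the same direction, until $\gamma\cup\gamma'$ is smooth. Then $\alpha'-\alpha=\mp\pi$. All this takes place in a convex neighbourhood of the triangle $x_n,x_{n+1},\bar x_{n+1}$ which contains no other marked point. So sliding along $\gamma\cup\gamma'$ undoes $T'$. Theorem \ref{th:zigzag} now gives
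\begin{equation}\label{eq:markov}
HF^{k+c_\mu\mp d_\mu}(\Delta_{n+1},T_\beta T_\sigma^{\pm1}\Delta_{n+1})\cong HF^k(\Delta_n,T_\beta\Delta_n).
\end{equation}

To find $c_\mu$, take $n=1$. By \eqref{eq:markov}, the lowest non-zero degree of $HF(\Delta_2,T_\sigma\Delta_2)$ is $c_\mu-d_\mu$. The highest non-zero degree of $HF(T_\sigma\Delta_2,\Delta_2)\cong HF(\Delta_2,T_\sigma^{-1}\Delta_2)$ is $c_\mu+3d_\mu$. By duality these add up to $\dim\Delta_2=4d_\mu$, so $c_\mu=d_\mu$. Thus the shift in \eqref{eq:markov} is $0$ for $\sigma$ and $2d_\mu$ for $\sigma^{-1}$. This is exactly the change in $e$, and (1) follows.

Part (2) is the case of the braid with one strand. For (3), the Euler characteristic is, up to sign, the intersection number of $\Delta$ and $T_\beta\Delta$. We can compute this number in $\oY$. There $T_\beta\Delta$ is isotopic to the image of $\Delta$ under the permutation of the upper factors given by $\beta$. So we get, up to sign, the Lefschetz number of this permutation of $\prod X_{\lam_j}$. That number is the product over the cycles of $\chi(X_\lam)=\dim V_\lam$.
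\end{proof}

\section{Comparison with Khovanov homology}
\subsection{The group $SL_2$}
We recall the setting of \cite[Section 5]{SS}. The slice used there is the space of $2\times2$ matrix polynomials $Q(z)=z^n+Q_1z^{n-1}+\dots+Q_n$ with $\operatorname{tr}Q_1=0$, fibred by $\det Q$. Its K\"ahler potential is a sum of functions of the single entries, with the same function for all entries of a given $Q_j$. We may take these functions to be radial. By \cite[Theorem 4.1]{K}, the fibre over a configuration $x$ with sum zero is $Y_x$, via $Q\mapsto(\operatorname{im}Q(x_i))\in(\mathbb P^1)^{2n}$.

Each crossingless matching has a Lagrangian, defined up to isotopy by iterated relative vanishing cycles, and compatible with parallel transport. The invariant is the Floer cohomology of the Lagrangian of a standard matching with its image under the braid. After an isotopy of the plane, the standard matching joins $x_j$ to $\bar x_j$ by a vertical segment, and the braid acts on the upper points.

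\begin{Proposition}\label{th:SS}
For $G=SL_2$, with all colours equal to the fundamental weight, $HF(\Delta,T_\beta\Delta)$ is the Floer cohomology group attached to $\beta$ in \cite{SS}.
\end{Proposition}
\begin{proof}
Consider the antiholomorphic involution which replaces each $Q_j$ by the conjugate transpose of its adjugate. It preserves the potential and covers complex conjugation of configurations. Its fixed points are the polynomials with quaternionic coefficients. Over a symmetric configuration it exchanges $\operatorname{im}Q(\bar x_j)$ with the orthogonal complement of $\operatorname{im}Q(x_j)$. So its fixed set in that fibre is $\Delta$. Parallel transport along symmetric paths commutes with the involution, and therefore preserves $\Delta$.

Now let a conjugate pair of points collide at a real point $a$. A quaternion of norm zero vanishes, so a fixed polynomial in the singular fibre has $Q(a)=0$. Thus the fixed set of that fibre is the copy of $\Delta_{n-1}$ in the critical locus $\{Q=(z-a)Q'\}$. The fixed set is proper over the path, by Lemma \ref{th:delta} and because the roots of $\det Q$ bound the coefficients of a monic quaternionic polynomial $Q$. So all points of $\Delta_n$ flow into $\Delta_{n-1}$. This means that $\Delta_n$ is contained in the relative vanishing cycle of $\Delta_{n-1}$. Both are closed connected manifolds of the same dimension, so they are equal.

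By induction, the Lagrangian of the vertical matching is $\Delta$. Its transport along $\beta$ is a family of Lagrangians for the potential of \cite{SS}. By section 3.2 and Proposition \ref{th:transport}, the last member represents $T_\beta\Delta$, and the Floer cohomology groups agree. The signs agree too, since $\V$ is spin here.
\end{proof}

\subsection{Levi subgroups}
We use the following result.

\begin{Theorem}[{\cite[Theorem 1.3]{AHM}}]\label{th:AHM}
Let an exact symplectic manifold, convex at infinity, carry a symplectic involution which preserves two compact exact Lagrangians $L_0,L_1$. Suppose that the fixed set has finitely many components. Suppose also that, on each component meeting both Lagrangians, the normal bundle stably has a Lagrangian subbundle whose restriction to $L_i^{\rm fix}$ is stably homotopic to the normal bundle of $L_i^{\rm fix}$ in $L_i$, for $i=0,1$. Then, over $\F_2$, the dimension of $HF(L_0,L_1)$ is at least the sum over the components of $\dim HF(L_0^{\rm fix},L_1^{\rm fix})$.
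\end{Theorem}

Let $\mu$ be minuscule and let $M\subset H$ be its centralizer. For a minuscule $\lam$, the Weyl orbit of $\lam$ splits into orbits of the Weyl group of $M$. Their dominant elements $\nu$ are minuscule weights of the dual group $M^\vee$, and $\dim V_\lam=\sum_\nu\dim V_\nu$.

\begin{Proposition}\label{th:levi}
For a knot $\kappa$, we have $\dim\HH_G(\kappa,\lam;\F_2)\ge\sum_\nu\dim\HH_{M^\vee}(\kappa,\nu;\F_2)$, where the second argument indicates the colour.
\end{Proposition}
\begin{proof}
The circle $\{c^\mu:|c|=1\}\subset K$ acts diagonally on $\oY$. It preserves $\pi_x$, $\phi_x$ and $\Delta$. Hence it preserves the representative of $T_\beta\Delta$ given by the flow in Proposition \ref{th:transport}. We apply Theorem \ref{th:AHM} to the involution $(-1)^\mu$, on a large sublevel set of $\phi_x$.

At the points of $X_\lam$ fixed by a maximal torus containing the circle, the weights of the circle on the tangent space lie in $\{-1,0,1\}$. Every component of the fixed set of the involution contains such a point. So the involution and the circle have the same fixed set, which is the disjoint union of the flag varieties $X_\nu$ of $M$. A component of the fixed set in $\oY$ is therefore given by a choice of weight of $M^\vee$ at each marked point.

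Since $\kappa$ is a knot, such a component meets both $\Delta$ and $T_\beta\Delta$ exactly when all the upper points have the same weight $\nu$ and all the lower points have its dual. By Grothendieck's theorem, an $M$ bundle on $\mathbb P^1$ is trivial if and only if the induced $H$ bundle is. So this component meets $Y_x$ in the corresponding variety for $M^\vee$. The fixed part of $\Delta$ is the antidiagonal for $M^\vee$. The fixed parts of its transports form a family of Lagrangians for the restricted potentials. By section 3.2 and Proposition \ref{th:transport}, the Floer cohomology of the fixed parts is $\HH_{M^\vee}(\kappa,\nu;\F_2)$, up to a shift.

It remains to check the condition on normal bundles, for which we may work with totally real subbundles. The normal bundle of a component splits into weight spaces $N_1\oplus N_{-1}$, which are dual by the non-degenerate invariant form $\pi_x$. A Hermitian metric then gives an antilinear isomorphism $j:N_1\to N_{-1}$. Its graph is a totally real subbundle over the whole component.

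The normal bundle of $L_i^{\rm fix}$ in $L_i$ is totally real and invariant under the circle. So it meets $N_{\pm1}$ trivially, and is the graph of another antilinear isomorphism $j_i$. The automorphism $j^{-1}j_i$ of $N_1$ defines a class in $K^1(L_i^{\rm fix})$. This group is zero, because $L_i^{\rm fix}$ is diffeomorphic to a product of flag varieties. Hence $j_i$ is stably homotopic to $j$, as required.
\end{proof}

\subsection{Detecting the unknot}
\begin{Theorem}\label{th:detect}
Let $\kappa$ be a knot coloured by a non-central minuscule weight $\lam$. Then
\[
\dim\HH_G(\kappa;\F_2)\ge\dim V_\lam+\dim\Kh(\kappa;\Q)-2 .
\]
In particular, $\dim\HH_G(\kappa;\F_2)=\dim V_\lam$ if and only if $\kappa$ is the unknot.
\end{Theorem}
\begin{proof}
Put $D(G,\lam)=\dim\HH_G(\kappa,\lam;\F_2)-\dim V_\lam$. This is non-negative for every minuscule weight, by Theorem \ref{th:main}(3). Simple factors of $H$ in which $\lam$ has zero component play no role in the construction, so we discard them. We then argue by induction on the rank of $H$.

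In rank one we have $H=PGL_2$. By \cite{AS}, the group of Seidel--Smith with rational coefficients is Khovanov homology with its bigrading collapsed. So Proposition \ref{th:SS} and the universal coefficient theorem give $D\ge\dim\Kh(\kappa;\Q)-2$.

In higher rank, let $\mu$ be the component of $\lam$ in one simple factor. This is a fundamental coweight of $H$, so its centralizer $M$ has semisimple rank one less than $H$, and in particular has a root. The Weyl orbit of $\lam$ spans the Cartan subalgebra, so one of the weights $\nu$ is non-central for $M^\vee$. Proposition \ref{th:levi} gives $D(G,\lam)\ge D(M^\vee,\nu)$, which completes the induction.

For the unknot we have $D=0$ by Theorem \ref{th:main}(2). For any other knot, Kronheimer--Mrowka \cite{KM} show that reduced Khovanov homology has rank greater than one. This rank is odd, so it is at least three. The reduced and unreduced complexes are the reductions modulo $X$ and modulo $X^2$ of Lee's complex, which is free over $\Q[X]$. So the unreduced rank is at least the reduced rank, and $D>0$.
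\end{proof}

\end{document}
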